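\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\age}{age}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
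\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Ms}{\overline{\mathcal{M}}}
\newcommand{\DD}{\mathfrak{D}}

\begin{document}
\title{On the birational automorphisms of finite covers of $M_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_g$ be the Teichm\"uller space of genus $g$, and let $M_\Gamma=T_g/\Gamma$ be the cover of the moduli space of curves attached to a subgroup $\Gamma$ of finite index in the mapping class group. The moduli spaces of Prym curves, of spin curves and of curves with level structure are of this form. By a theorem of \textit{H. L. Royden}, isomorphisms between such covers come from mapping classes. We prove that if $g\geq 1000$ the same is true of birational maps, with no assumption on the subgroups. In particular, the function field of $M_\Gamma$ determines $\Gamma$ up to conjugacy, and every birational automorphism of $M_\Gamma$ is a deck transformation. We deduce that the automorphism group of the field of modular functions of all finite levels on $T_g$ is the profinite completion of the mapping class group.
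\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Many moduli spaces in the theory of algebraic curves are finite covers of $M_g$ which are unramified in the orbifold sense. These covers are the quotients $M_\Gamma=T_g/\Gamma$ of the Teichm\"uller space by the subgroups $\Gamma$ of finite index in the mapping class group $\Mod_g$. Each has a natural compactification $\Mb_\Gamma$, finite over the Deligne--Mumford space $\Mb_g$.

Their biregular symmetries are well understood. In \cite{Ro} \textit{H. L. Royden} proved that every automorphism of $T_g$ is a mapping class, and for $g\geq 4$ it follows that every isomorphism $M_\Gamma\to M_{\Gamma'}$ is induced by one. For the automorphisms of the spaces $\Mb_{g,n}$ see \cite{GKM}, \cite{BM} and \cite{Ma}. On the birational side most of the work concerns the Kodaira dimension, see \cite{HM}, \cite{EH} for $M_g$, and \cite{FL}, \cite{Fa}, \cite{FV} for Prym and spin curves. If $g\geq 24$ then every $M_\Gamma$ is of general type, so its group $\Bir(M_\Gamma)$ of birational automorphisms is finite. This leaves open which finite group it is, and whether two different covers can be birational.

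For Siegel modular varieties the question was treated by \textit{E. Freitag}, \textit{R. Weissauer} and \textit{S. Tsuyumine} \cite{Fr}, \cite{We}, \cite{Ts}. If $g\geq 10$ then every divisor of $A_g$ is of general type, while the boundary divisors of its level covers are not, and this determines the birational automorphisms of these covers. For curves the Kodaira dimension does not detect the boundary, since in large genus most boundary divisors of $\Mb_g$ are of general type. Moreover, for an arbitrary $\Gamma$ we have no description of the divisor classes or of the canonical model of $\Mb_\Gamma$ to work with.

In this paper we solve the problem for all covers at once, provided that the genus is large.

\begin{maintheorem}\label{thA}
Let $g\geq 1000$, and let $\Gamma,\Gamma'\subseteq\Mod_g$ be subgroups of finite index. Every birational map $M_\Gamma\dashrightarrow M_{\Gamma'}$ is induced by a mapping class $\gamma$ with $\gamma\Gamma\gamma^{-1}=\Gamma'$, and extends to an isomorphism $\Mb_\Gamma\to\Mb_{\Gamma'}$. In particular:
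\begin{itemize}
\item[-] $M_\Gamma$ and $M_{\Gamma'}$ are birational if and only if $\Gamma$ and $\Gamma'$ are conjugate,
\item[-] $\Bir(M_\Gamma)=\Aut(\Mb_\Gamma)=\Aut(M_\Gamma)\cong N(\Gamma)/\Gamma$, where $N(\Gamma)$ is the normalizer of $\Gamma$ in $\Mod_g$.
\end{itemize}
\end{maintheorem}

The bound on $g$ does not depend on the subgroups, which need not be normal, torsion free or congruence subgroups. For instance, the moduli space of curves with a full symplectic level $r$ structure has birational automorphism group $Sp(2g,\ZZ/r\ZZ)$, while the moduli spaces of Prym curves and of even and odd spin curves have no nontrivial birational automorphism. Some hypothesis on the genus is needed, because $M_g$ is rational for $g\leq 6$. The value $1000$ has not been optimized, and we do not treat smaller genera or marked points.

Passing to the limit over all covers we get an analogue of \textit{G. Shimura}'s theorem on the automorphisms of the field of elliptic modular functions \cite[Chapter 6]{Sh}.

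\begin{maintheorem}\label{thB}
Let $g\geq 1000$, and let $\mathcal{K}_g=\bigcup_\Gamma\CC(M_\Gamma)$, where $\Gamma$ runs over the subgroups of finite index in $\Mod_g$. Then $\Aut(\mathcal{K}_g/\CC)$ is the profinite completion of $\Mod_g$.
\end{maintheorem}

As in Royden's proof, we recover a curve from the tangent space to its moduli, where it appears as the locus of Schiffer variations. Royden detects this locus with the Kobayashi metric, which is not a birational invariant. We use instead a numerical property, measured on Teichm\"uller curves: the line bundle of Schiffer variations has very small degree compared with the canonical class. A tangent vector at a curve $C'$ defines a rank two bundle on $C'$. By the relative Bogomolov inequality of \textit{A. Moriwaki} \cite{Mo}, and an argument in the manner of \textit{I. Reider} \cite{Re}, a birational map sends the Schiffer variations of a curve $C$ to vectors whose bundle is very unstable. The destabilizing line bundles give a nonconstant map from $C$ to the Jacobian of $C'$, and a theorem of \textit{F. Bardelli} and \textit{G. P. Pirola} \cite{BP} yields $C\cong C'$. The error term in this argument comes from the divisors of $M_\Gamma$ which are sent to the boundary of $\Mb_{\Gamma'}$. We control it by showing that $\Mb_{\Gamma'}\to\Mb_g$ must be highly ramified along them.

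Section \ref{COV} collects what we need on the covers, on divisor classes and on automorphisms of stable curves. In Section \ref{DIV} we study the effect of a birational map on divisors. Theorems \ref{thA} and \ref{thB} are proved in Section \ref{BIR}.

\section{Finite covers of $M_g$ and divisor classes on $\Mb_g$}\label{COV}
The ground field is $\CC$, and from now on $g\geq 1000$. Our general references are \cite{ACG} and \cite{HM}. Let $\pi:\Ms_{g,1}\to\Ms_g$ be the universal curve over the stack of stable curves. We identify rational divisor classes on these stacks and on their coarse spaces. As usual $\lambda$ is the Hodge class, $\delta_i$ is the class on the stack of the boundary divisor $\Delta_i$, and
$$\delta=\sum\delta_i,\qquad \psi=c_1(\omega_\pi),\qquad \kappa=\pi_*(\psi^2)=12\lambda-\delta .$$
The class $\lambda$ is semiample, $\kappa$ is ample, and $\psi$ is nef and $\pi$-ample. Hence $\psi+\epsilon\kappa$ is ample on $\Mb_{g,1}$ for every $\epsilon>0$.

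The cotangent bundle and the logarithmic cotangent bundle of $\Ms_g$ are
$$\Omega=\pi_*(\Omega_\pi\otimes\omega_\pi)\ \subset\ \Lambda=\pi_*(\omega_\pi^{2}),\qquad c_1(\Omega)=13\lambda-2\delta,\quad c_1(\Lambda)=13\lambda-\delta .$$
Near a curve with one node, where the universal curve has local equation $xy=t$, we have
\begin{equation}\label{residue}
\Lambda/\Omega\cong\OO/(t),\qquad h\cdot(dx/x)^2\longmapsto h \bmod (x,y).
\end{equation}

Let $\Gamma\subseteq\Mod_g$ be a subgroup of finite index. Then $M_\Gamma$ is the coarse space of a finite \'etale cover of $\mathcal{M}_g$. It is \'etale over the locus $M_g^\circ$ of smooth curves without automorphisms, whose complement in $M_g$ has codimension $g-2$. We denote by $p:\Mb_\Gamma\to\Mb_g$ the normalization of $\Mb_g$ in the field $F=\CC(M_\Gamma)$, and by $\partial\Mb_\Gamma$ the reduced divisor $\Mb_\Gamma\setminus M_\Gamma$.

\begin{Definition}
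We identify a prime divisor on a normal model of $F$ with its valuation. It is an \textit{interior} divisor of $M_\Gamma$ if its center on $\Mb_\Gamma$ is a divisor meeting $M_\Gamma$, a \textit{boundary} divisor if its center is a component of $\partial\Mb_\Gamma$, and \textit{exceptional} otherwise. The \textit{width} $\ell(P)$ of a boundary divisor $P$ is its coefficient in $p^*\delta$.
\end{Definition}

\begin{Remark}\label{local}
The deformation space of a stable curve is a polydisc in which the boundary is $\{t_1\cdots t_k=0\}$. A finite \'etale cover of the complement of the boundary becomes trivial after extracting roots of the $t_j$. Therefore $\Mb_\Gamma$ has finite quotient singularities.

Let $\Delta^\circ\subset\Mb_g$ be the locus of curves with one node and with no nontrivial automorphism other than the involution of an elliptic tail. It is dense in the boundary, and $\Mb_g$ is smooth along it. Over $\Delta^\circ$ the variety $\Mb_\Gamma$ is smooth as well. It has local coordinates $(u,w_2,\dots,w_{3g-3})$ in which the boundary is $P=\{u=0\}$, and such that $(t=u^{\ell(P)},w_2,\dots,w_{3g-3})$ are coordinates on the deformation space. Here $\ell(P)$ is an integer, except that over $\Delta_1$ it may be half an integer. In particular
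\begin{equation}\label{logcan}
K_{\Mb_\Gamma}+\partial\Mb_\Gamma\sim_\QQ p^*(13\lambda-\delta).
\end{equation}
\end{Remark}

Let $C$ be the universal curve over $F$. The Kodaira--Spencer map identifies $H^0(C,\omega_C^2)$ with $\Omega_{F/\CC}$.

\begin{Lemma}\label{lattice}
Let $P$ be a prime divisor on a normal model $W$ of $F$. Let $R$ be a discrete valuation ring dominating $\OO_{W,P}$ over which $C$ has a stable model, and let $\Omega_R\subseteq\Lambda_R$ be the pull-backs of $\Omega\subset\Lambda$. Then $\Lambda_R\subseteq\Omega_W(\log P)\otimes R$. Furthermore:
\begin{itemize}
\item[-] if $P$ is interior then $\Lambda_R=\Omega_W\otimes R$,
\item[-] if $P$ is a boundary divisor then $\Lambda_R=\Omega_W(\log P)\otimes R$, and if also $\ell(P)\geq 1$ then $\Omega_R\subseteq\Omega_W\otimes R$.
\end{itemize}
\end{Lemma}
\begin{proof}
The statements do not depend on the choice of $R$, so we may take for $R$ the local ring of a divisor $P'$ on a finite cover $W'$ of $W$. Logarithmic forms pull back to logarithmic forms, and at the generic point of $P'$ the sheaf $\Omega_{W'}(\log P')$ is the pull-back of $\Omega_W(\log P)$. This gives the first inclusion. The interior case holds because $M_\Gamma\to M_g$ is \'etale in codimension one. In the boundary case, with $\ell=\ell(P)$, we have $dt/t=\ell\,du/u$ and $dt=\ell u^{\ell-1}du$.
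\end{proof}

\subsubsection*{Effective and pseudo-effective classes}
We use two divisors from \cite{HM} and \cite{EH}. If $g$ is odd, the Brill--Noether divisor has class a positive multiple of
$$(g+3)\lambda-\frac{g+1}{6}\delta_0-\sum_{i\geq 1}i(g-i)\delta_i .$$
If $g=2k-2$, the Petri divisor has class a positive multiple of $(6k^2+k-6)\lambda-\sum b_i\delta_i$, where $b_0=k(k-1)$ and $b_i\geq b_1=(2k-3)(3k-2)$ for $i\geq 1$. Rescaling, and adding boundary divisors and a multiple of $\lambda$, we get in both cases an effective $\QQ$-divisor
\begin{equation}\label{slope}
\DD\sim_\QQ s\lambda-\delta-4\delta_1,\qquad s=6.02 .
\end{equation}

\begin{Remark}\label{mult}
By \cite{AC} the group $\Pic(\Ms_g)$ is freely generated by $\lambda$ and the $\delta_i$. A prime divisor $P$ meeting $M_g$ has positive degree on some complete curve in $M_g$, because the boundary of the Satake compactification has codimension two. So the coefficient of $\lambda$ in its class is a positive integer. It follows that the multiplicity of $P$ in an effective $\QQ$-divisor of class $a\lambda-\sum b_i\delta_i$ is at most $a$.
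\end{Remark}

The pull-back of a class by a dominant rational map from a normal variety to a projective variety is the Weil divisor class which extends the pull-back on the domain of definition.

\begin{Lemma}\label{can}
Let $W$ be a normal projective model of $F$, and let $p:W\dashrightarrow\Mb_g$ be the induced map. Then
$$K_W\sim_\QQ\tfrac17\,p^*\kappa+G_W ,$$
where $G_W$ is an effective $\QQ$-divisor in which every interior divisor of $M_\Gamma$ has multiplicity at most $12$.
\end{Lemma}
\begin{proof}
The canonical class of the coarse space is $K_{\Mb_g}=13\lambda-2\delta-\delta_1$. Since $13s<79$, the class
$$K_{\Mb_g}-\tfrac17\kappa=\tfrac{13}{7}\DD+\tfrac{79-13s}{7}\lambda+\tfrac{45}{7}\delta_1$$
contains an effective $\QQ$-divisor $G$. By Remark \ref{mult} the components of $G$ meeting $M_g$ have multiplicity at most $79/7<12$.

We may assume that $W$ is smooth and $p$ is a morphism, since the general case follows by push-forward. Write $K_W=p^*K_{\Mb_g}+R$ and set $G_W=p^*G+R$. By \cite[Theorem 1]{HM}, pluricanonical forms on the smooth locus of $\Mb_g$ extend holomorphically to a resolution. Hence $p^*H+G_W\geq 0$ for every effective $H\sim_\QQ\frac17\kappa$. Taking $H$ general we get $G_W\geq 0$. Finally, $p$ is \'etale at the generic point of an interior divisor.
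\end{proof}

The next lemma is obtained by intersecting with Teichm\"uller curves, as in \cite{CM}.

\begin{Lemma}\label{origami}
If $a,b>0$ and $a\psi-b\kappa$ is pseudo-effective on $\Mb_{g,1}$ then $a\geq 2g(g-1)b$.
\end{Lemma}
\begin{proof}
After adding a small multiple of the ample class $\psi+\kappa$, we may assume that the class contains an effective divisor $H$. Let $(C,z)$ be a smooth pointed curve outside $H$. There is a nonzero holomorphic one-form on $C$ vanishing at $z$ to order at least $g-1$. Relative periods are local coordinates on the space of forms with given orders of zeros. So, moving $(C,z)$ slightly and rescaling, we may assume that they lie in $\ZZ[i]$. Integration then gives a cover $C\to\CC/\ZZ[i]$, branched only over the origin, with ramification index at least $g$ at $z$.

Now let the elliptic curve vary. After a finite base change we get a family of admissible covers $\mathcal{C}\to\mathcal{E}$ over a smooth complete curve $B$. Here $\mathcal{E}\to B$ is a family of stable pointed curves of genus one, whose Hodge bundle $\mathcal{L}$ has degree $d>0$. The points over the origin form disjoint sections $S_j$ of the smooth locus of $f:\mathcal{C}\to B$, with ramification indices $e_j$. We may assume that $z\in S_1$. We have
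$$\omega_f=f^*\mathcal{L}\Big(\sum(e_j-1)S_j\Big).$$
This has nonnegative degree on all components of fibers, so it is the pull-back of the dualizing sheaf of the stable model. By adjunction $\omega_f\cdot S_j=-S_j^2$, and therefore $\omega_f\cdot S_j=d/e_j$. The curve $B\to\Mb_{g,1}$ given by $S_1$ satisfies
$$\psi\cdot B=d/e_1\leq d/g,\qquad \kappa\cdot B=\omega_f\cdot\omega_f\geq(2g-2)d .$$
It is not contained in $H$, so $ad/g\geq b(2g-2)d$.
\end{proof}

The following is a special case of Moriwaki's relative Bogomolov inequality \cite{Mo}. We include a proof because our base will not be complete.

\begin{Lemma}\label{bog}
Let $f:\mathcal{X}\to Y$ be a flat projective morphism of smooth quasi-projective varieties whose generic fiber is a smooth curve of genus $g$. Let $V$ be a vector bundle of rank two on $\mathcal{X}$, semistable on the geometric generic fiber. Then $f_*(4c_2(V)-c_1(V)^2)$ is a limit of effective classes in a finite dimensional subspace of $\Pic(Y)_\QQ$. The same holds for $-f_*(A^2)$, if $A$ is a $\QQ$-divisor of degree zero on the fibers.
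\end{Lemma}
\begin{proof}
Fix a line bundle $\mathcal{B}$ of relative degree $d>2g-2$, and a prime divisor $T\subset\mathcal{X}$ of relative degree greater than $d$. Removing a subset of codimension two from $Y$, we may assume that $T\to Y$ is finite. The bundle $V_n=\Sym^{2n}V\otimes(\det V)^{-n}\otimes\mathcal{B}$ is semistable of slope $d$ on the generic fiber. Hence $R^1f_*V_n$ is torsion, and $f_*V_n\to f_*(V_n|_T)$ is injective.

Choose a divisor $H$ on $Y$ such that $V|_T$, $(\det V)^{-1}|_T$ and $\mathcal{B}|_T$ embed in sums of copies of $\OO_T(f^*H)$, and $f_*\OO_T$ embeds in a sum of copies of $\OO_Y(H)$. Then $f_*V_n$, which has rank $r_n=(2n+1)(d+1-g)$, embeds in a sum of copies of $\OO_Y((3n+2)H)$. So $r_n(3n+2)H-c_1(Rf_*V_n)$ is effective. By Grothendieck--Riemann--Roch
$$c_1(Rf_*V_n)=-\frac{n(n+1)(2n+1)}{6}\,f_*\big(4c_2(V)-c_1(V)^2\big)+(2n+1)\,c_1(Rf_*\mathcal{B}).$$
Divide by $n^3$ and let $n\to\infty$. For the last statement, clear denominators and take $V=\OO\oplus\OO(A)$.
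\end{proof}

\subsubsection*{Automorphisms of stable curves}
Let $\sigma$ be an automorphism of a stable curve $C$ of genus $g$. Write its eigenvalues on $H^0(C,\Omega_C\otimes\omega_C)$ as $e^{2\pi ia_j}$ with $0\leq a_j<1$, and set $\age(\sigma)=\sum a_j$. We say that a component of $C$ is \textit{moved} if $\sigma$ is not the identity on it, and we denote by $m(\sigma)$ the degree of $\omega_C$ on the union of the moved components. An \textit{elliptic tail} is a component of arithmetic genus one which meets the rest of $C$ in a single point.

\begin{Theorem}[{\cite[Theorem 2]{HM}}]\label{HM2}
If $\sigma\neq 1$ then either $\age(\sigma)\geq 1$, or the only moved component is an elliptic tail.
\end{Theorem}

We also need an estimate which grows with $m(\sigma)$. Other lower bounds for the age can be found in \cite[Section 3]{CG}.

\begin{Lemma}\label{agelemma}
We have $m(\sigma)\leq 10\age(\sigma)$.
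\end{Lemma}
\begin{proof}
For a component $Z$ let $\tilde Z$ be its normalization and $h$ the genus of $\tilde Z$. Let $S_Z\subset\tilde Z$ be the set of the $k$ points lying over nodes of $C$, and let $d=2h-2+k$ be the degree of $\omega_C$ on $Z$. As a representation of $\langle\sigma\rangle$, the space $H^0(C,\Omega_C\otimes\omega_C)$ is the sum of a line for each node and of the spaces $H^0(\tilde Z,\omega^2(S_Z))$, of dimension $3h-3+k$.

Define the weight of a summand as its dimension minus the real part of the trace of $\sigma$ on it, the trace being zero if the summand is not invariant. The weights are nonnegative, and their sum is
$$\sum(1-\cos 2\pi a_j)\leq 5\age(\sigma).$$
So it suffices to show that this sum is at least $m(\sigma)/2$. A node which is not fixed has weight one, and we transfer one half of it to the component of each of its two branches. Let $\tau(Z)$ be the resulting weight of $Z$. There are three kinds of moved components.

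\begin{itemize}
\item[(\textit{a})] $Z$ is not invariant. Then $\tau(Z)\geq d+h-1$, which is at least $d/2$ unless $(h,k)=(0,3)$. In that case some node on $Z$ is not fixed, for otherwise $C=Z\cup\sigma(Z)$ would have genus two. So $\tau(Z)\geq d/2$ always.

\item[(\textit{b})] $Z$ is invariant and is not an elliptic tail. We apply the holomorphic Lefschetz formula to $\omega^2(S_Z)$, which has no $H^1$. A fixed point with rotation $\zeta$ contributes $\zeta/(1-\zeta)$ to the trace if it is in $S_Z$, and $\zeta^2/(1-\zeta)$ otherwise. The first number has real part $-1/2$, and the second has real part at most $1/2$. There are at most $2h+2$ fixed points. If $k_0$ of them are in $S_Z$, the real part of the trace is at most $h+1-k_0$, and the weight of $Z$ before the transfer is at least $d-2+k_0$.

Let $t\leq k_0$ be the number of invariant elliptic tails attached to $Z$. We claim that $\tau(Z)\geq(d+t)/2$. This is clear if $C$ is the union of $Z$ and these tails, because then $d+t=2g-2\geq 4$. Otherwise $Z$ meets a further component at a point $y$. Either $y$ is fixed, or $y$ and $\sigma(y)$ are two nodes which are not fixed. In both cases $\tau(Z)\geq d+t-1$. This is enough unless $d=1$ and $t=0$. Then $Z$ is a smooth rational curve containing three nodes, at least two of which are not fixed, and $\tau(Z)\geq 1$.

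\item[(\textit{c})] $Z$ is an invariant elliptic tail, so that $d=1$. The adjacent component is invariant. If it is moved then $Z$ has been counted in (\textit{b}). Otherwise $\sigma$ acts on the line of the node joining them by a nontrivial root of unity of order at most six, and this node has weight at least $1/2$.
\end{itemize}
Adding up these contributions gives the lemma.
\end{proof}

\section{Divisors of $\Mb_\Gamma$}\label{DIV}
In this section we show that a birational map between two covers sends an interior divisor either to an interior divisor or to a boundary divisor of large width. To exclude contractions we look at the birational type of the divisor, as in \cite{Fr}. The nefness of the dualizing sheaf is used as in \cite{Xi}.

\begin{Proposition}\label{uniruled}
No prime divisor of $M_g$ is uniruled.
\end{Proposition}
\begin{proof}
Let $P\subset\Mb_g$ be the closure of a uniruled divisor of $M_g$. Choose a dominant, generically finite rational map $W=\PP^1\times U\dashrightarrow P$ with $U$ smooth. The general curve of $P$ has no automorphisms, so we have a smooth curve over $\CC(W)$. It acquires stable reduction in codimension one on a normal Galois cover $W'\to W$, with group $G$. Subsets of codimension two do not dominate $U$. So, after shrinking $U$, we have a $G$-equivariant family of stable curves over the whole of $W'$.

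Let $B\cong\PP^1$ be a general fiber of $W\to U$, and let $B'\subset W'$ be its preimage, a smooth and possibly disconnected curve. All degrees will be computed on $B'$ and divided by $|G|$. We write $\lambda\cdot B$, $\delta\cdot B$ and so on for the resulting numbers.

Fix $x\in B$ and a point $x'\in B'$ over it. Locally the cover is $u=u'^{\,r}$, where $u$ restricts to a coordinate on $B$ at $x$. We normalize orders of vanishing at $x'$ so that $u$ has order one. The generator $u'\mapsto e^{2\pi i/r}u'$ of the stabilizer of $x'$ induces an automorphism $\sigma_x$ of the stable curve $C_x$ over $x'$. Choose coordinates $t_j$ on the deformation space of $C_x$ which are eigenfunctions of $\sigma_x$, with eigenvalues $e^{2\pi ia_j}$ and $0\leq a_j<1$. The classifying map is equivariant, so
\begin{equation}\label{eigen}
t_j=u^{a_j}h_j,\qquad h_j\text{ holomorphic on $W$ near $x$}.
\end{equation}
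Let $\Sigma=\{x\in B:\sigma_x\neq 1\}$. It is cut out on $B$ by a union $\Sigma_W$ of components of the branch divisor. By (\ref{eigen}) the differential of the classifying map gives a generically surjective map of vector bundles on $B'$
$$\rho:\Omega|_{B'}\longrightarrow\Omega_W(\log\Sigma_W)|_{B'} .$$
The target has rank $3g-4$ and degree $|\Sigma|-2$. The kernel $L$ is a $G$-invariant line subbundle. For $x\in\Sigma$ let $e^{2\pi ia_x}$, with $0\leq a_x<1$, be the eigenvalue of $\sigma_x$ on the fiber of $L$. A basis of $\Omega/L$ at $x'$ is obtained from the $dt_j$ by omitting one with $a_j=a_x$, and $\rho(dt_j)$ is divisible by $u^{a_j}$. Taking the determinant of the map induced on $\Omega/L$ we get
\begin{equation}\label{det}
(13\lambda-2\delta)\cdot B-\deg L+\sum_{x\in\Sigma}\big(\age(\sigma_x)-a_x\big)\leq|\Sigma|-2 .
\end{equation}

Next we bound $\deg L$. Let $f:\mathcal{C}\to B'$ be the stable family. The inclusion $L\subset\Lambda|_{B'}$ is a section of $\omega_f^2\otimes f^*L^{-1}$. Near a general point of a component of $C_x$ which is not moved, there are coordinates $(u',w)$ on $\mathcal{C}$ with $w$ invariant. A local generator of $L$ which is an eigenvector has the form $h(u',w)\,dw^2$, where $h$ has eigenvalue $e^{2\pi ia_x}$. So $h$ is divisible by $u^{a_x}$. Set $m_x=m(\sigma_x)$. Intersecting the divisor of our section with the nef class $\omega_f$ we obtain
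\begin{equation}\label{xiao}
(2g-2)\deg L+\sum_{x\in\Sigma}a_x(2g-2-m_x)\leq 2\,\kappa\cdot B .
\end{equation}
Since $a_x<1$, inequalities (\ref{det}) and (\ref{xiao}) give
\begin{equation}\label{global}
\Big(13\lambda-2\delta-\frac{\kappa}{g-1}\Big)\cdot B+\sum_{x\in\Sigma}\Big(\age(\sigma_x)-1-\frac{m_x}{2g-2}\Big)\leq -2 .
\end{equation}
Let $\delta(x)$ and $\delta_1(x)$ be the contributions of $x$ to $\delta\cdot B$ and $\delta_1\cdot B$.

\begin{claim}
For every $x\in\Sigma$ we have $\age(\sigma_x)-1-\frac{m_x}{2g-2}\geq-\frac18\delta(x)-6\delta_1(x)$.
\end{claim}
If $m_x\geq 11$ the left hand side is positive by Lemma \ref{agelemma}. Assume that $m_x\leq 10$. Then some node joins a component which is not moved to a moved component $Z$, necessarily invariant. The normalization of $Z$ has genus $h\leq 5$ and at most $12$ points over nodes, one of which is fixed. The order of $\sigma_x$ on $Z$ is at most $11$ if $h=0$, at most $6$ if $h=1$, and at most $4h+2\leq 22$ if $h\geq 2$, by Wiman's bound. The smoothing parameter of the node is an eigenfunction whose eigenvalue is a primitive root of unity of this order. By (\ref{eigen}) we get $\delta(x)\geq 1/22$, and so
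$$\frac18\delta(x)\geq\frac1{176}\geq\frac{10}{2g-2}\geq\frac{m_x}{2g-2}.$$
By Theorem \ref{HM2}, either $\age(\sigma_x)\geq 1$ or $Z$ is an elliptic tail. In the second case the same argument gives $\delta_1(x)\geq 1/6$. The claim follows.

From (\ref{global}), the claim and (\ref{slope}) we deduce
\begin{equation}\label{last}
\Big(\big(13-\tfrac{17}{8}s\big)\lambda+\tfrac{17}{8}\DD+\tfrac52\delta_1-\frac{\kappa}{g-1}\Big)\cdot B\leq-2 .
\end{equation}
The differential of a local equation of $P$ maps $\OO(-P)|_{B'}$ injectively to $L$. Hence, by (\ref{xiao}), $P\cdot B\geq-\deg L\geq-\kappa\cdot B/(g-1)$. The image of $B$ lies in no component of $\DD$ other than $P$, so Remark \ref{mult} gives $\DD\cdot B\geq-s\,\kappa\cdot B/(g-1)$. Since $\kappa\cdot B\leq 12\lambda\cdot B$, the left hand side of (\ref{last}) is at least
$$\Big(13-\tfrac{17}{8}s-\frac{12}{g-1}\big(1+\tfrac{17}{8}s\big)\Big)\lambda\cdot B\geq(0.2075-0.1657)\,\lambda\cdot B\geq 0 .$$
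This contradicts (\ref{last}).
\end{proof}

For the rest of the paper we set $X=M_\Gamma$ and $X'=M_{\Gamma'}$, with compactifications $\overline X$ and $\overline{X'}$, and we fix a birational map $\varphi:X\dashrightarrow X'$. We use it to identify the two function fields with a single field $F$. Every model of $F$ then has two rational maps to $\Mb_g$. We call $p$ the one which factors through $\overline X$, and $q$ the one which factors through $\overline{X'}$.

\begin{Corollary}\label{nocontr}
No interior divisor of $X'$ is exceptional for $X$, and no interior divisor of $X$ is exceptional for $X'$.
\end{Corollary}
\begin{proof}
Let $P$ be exceptional for $X$. By Remark \ref{local} an \'etale neighborhood of the generic point of its center on $\overline X$ has a smooth finite cover. The valuation of $P$ extends to a divisorial valuation whose center on this cover has codimension at least two. The corresponding divisor is ruled by Abhyankar's theorem \cite[Theorem VI.1.2]{Ko}, so $P$ is uniruled. If $P$ were interior for $X'$, its image in $M_g$ would contradict Proposition \ref{uniruled}. The second statement follows by symmetry.
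\end{proof}

We now compare normal bundles. A boundary divisor of small width is covered by curves on which its normal bundle is very negative.

\begin{Construction}\label{test}
Through a general point of each $\Delta_i$ there is a complete curve $B_0\subset\Delta^\circ$ with $\lambda\cdot B_0=0$ and $\delta\cdot B_0<0$.

If $1\leq i\leq g/2$, keep the two components fixed and move the node along the component of genus $g-i$.

If $i=0$, the curve is obtained by gluing two points $y_1,y_2$ of a curve $C_0$ of genus $g-1$ without automorphisms. Under the difference map from $C_0\times C_0$ to the Jacobian, the preimage of the origin is the diagonal. Take a hyperplane section of the Jacobian which contains $y_1-y_2$ and misses the origin. Its preimage contains a complete curve through $(y_1,y_2)$ disjoint from the diagonal, and we glue the pairs of points parametrized by this curve.

In both cases the normalizations of the fibers do not vary, so $\lambda\cdot B_0=0$. Furthermore, $-\delta\cdot B_0$ is the sum of the degrees of the cotangent lines to the two branches at the node, which is positive.
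\end{Construction}

On the other hand, the normal bundle of an interior divisor is bounded from below by means of the following symmetric tensors.

\begin{Lemma}\label{norm}
Let $\eta$ be a nonzero quadratic differential on a smooth curve $C$ of genus $g$, and let $\epsilon>0$ be rational. There exist an integer $e>0$, a line bundle $\mathcal{A}$ on $\Mb_g$ of class $e\big(\frac{1}{g-1}+2\epsilon\big)\kappa$, and a homogeneous polynomial map $\xi:\Lambda\to\mathcal{A}$ of degree $e$ on $\Ms_g$, such that $\xi(\eta)\neq 0$.
\end{Lemma}
\begin{proof}
Let $H\subset\Ms_{g,1}$ be a general divisor of class $a(\psi+\epsilon\kappa)$, with $a$ large and divisible. It misses the zeros of $\eta$ on the fiber $C$. It is finite and flat of degree $e=a(2g-2)$ over an open substack of $\Ms_g$ which contains $[C]$ and whose complement has codimension at least two. On this substack let $\xi$ be the map which restricts a quadratic differential to $H$ and takes its norm. Then $\xi(\eta)\neq 0$, and $\xi$ takes values in a line bundle of class
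$$\pi_*(2\psi\cdot H)=2a\big(1+\epsilon(2g-2)\big)\kappa=e\Big(\frac{1}{g-1}+2\epsilon\Big)\kappa .$$
Both the line bundle and $\xi$ extend to the smooth stack $\Ms_g$. After replacing $\xi$ by a power, the line bundle descends to $\Mb_g$.
\end{proof}

\begin{Theorem}\label{width}
An interior divisor of $X$ is either an interior divisor of $X'$, or a boundary divisor of $X'$ of width at least $100$.
\end{Theorem}
\begin{proof}
By Corollary \ref{nocontr} we only have to consider a component $P$ of $\partial\overline{X'}$ which is interior for $X$. Let $\ell$ be its width. By Lemma \ref{can}, applied to the map $p$, we have $K_{\overline{X'}}\sim_\QQ\frac17p^*\kappa+G$, where $G$ is effective and has multiplicity at most $12$ along $P$.

Choose a general point $x\in P$. Then $p$ is defined and \'etale at $x$, we have $p(x)\in M_g^\circ$, and $x$ lies on no component of $G$ other than $P$. Let $B\subset P$ be an irreducible complete curve through $x$ lying over a curve of Construction \ref{test}. By Remark \ref{local} it has a smooth open neighborhood $U\subset\overline{X'}$ which meets no other component of $\partial\overline{X'}$. On $U$ we have $q^*\delta=\ell P$. Hence $\beta:=-P\cdot B$ is positive, and by (\ref{logcan})
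\begin{equation}\label{upper}
(\ell+1)\beta=K_{\overline{X'}}\cdot B\geq\tfrac17\,p^*\kappa\cdot B-12\beta .
\end{equation}

The conormal line of $P$ at $x$ is spanned by a quadratic differential $\eta$ on the curve $p(x)$. Let $\xi$ be as in Lemma \ref{norm}. Its pull-back by $p$ is a rational section of $\Sym^eT_U\otimes p^*\mathcal{A}$. Every prime divisor of $U$ is either $P$ or an interior divisor of $X'$. By Corollary \ref{nocontr} none of them is exceptional for $X$. So, by Lemma \ref{lattice} applied to $X$, at each of them we have $\Omega_U\otimes R\subseteq\Lambda_R$. Thus $p^*\xi$ is regular in codimension one, and therefore on $U$.

Evaluating $p^*\xi$ on the conormal bundle of $P$ we get a section of $\OO(eP)\otimes p^*\mathcal{A}$ on $P\cap U$ which does not vanish at $x$. This line bundle has then nonnegative degree on $B$, that is
$$\beta\leq\Big(\frac1{g-1}+2\epsilon\Big)p^*\kappa\cdot B .$$
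Letting $\epsilon\to 0$ we obtain $p^*\kappa\cdot B\geq(g-1)\beta$. Now (\ref{upper}) gives $\ell\geq\frac{g-1}{7}-13>100$.
\end{proof}

\section{Birational automorphisms of $M_\Gamma$}\label{BIR}
Our goal is to prove that $p=q$. Let $x\in X$ be a general point, and let $C_x$ and $C'_x$ be the curves corresponding to $p(x)$ and $q(x)$. The differentials of $p$ and $q$ give isomorphisms
$$H^0(C_x,\omega^2)^\vee\cong T_xX\cong H^0(C'_x,\omega^2)^\vee .$$
So both curves are bicanonically embedded in the projective space of lines in $T_xX$. The points of a bicanonical curve are its Schiffer variations.

\begin{Definition}
For an effective divisor $D$ on $C'_x$, the span $\langle D\rangle$ is the linear space of the functionals which vanish on $H^0(C'_x,\omega^2(-D))$. For $k\leq 2g-3$ we denote by $\Sec_k(C'_x)$ the union of the spans of the effective divisors of degree $k$. It is a closed subvariety.
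\end{Definition}

We will show that $C_x$ lies on a small secant variety of $C'_x$. First we compare the polarizations coming from the two covers.

\begin{Lemma}\label{compare}
Let $W$ be a smooth projective model of $F$ dominating $\overline X$ and $\overline{X'}$. Then the class $q^*(13\lambda-\delta)-\frac17p^*\kappa$ contains an effective $\QQ$-divisor.
\end{Lemma}
\begin{proof}
Let $\nu:W\to\overline{X'}$ be the birational morphism. By Lemma \ref{can} we have $K_W\sim_\QQ H+G_W$, where $H\sim_\QQ\frac17p^*\kappa$ can be chosen effective and without $\nu$-exceptional components. The effective divisor $\nu_*(H+G_W)+\partial\overline{X'}$ is $\QQ$-Cartier, and by (\ref{logcan}) its pull-back has class $q^*(13\lambda-\delta)$. This pull-back is greater than or equal to $H$.
\end{proof}

Next we assemble the Schiffer variations of the curves $C_x$ into a rank two bundle on the family of the curves $C'_x$.

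\begin{Construction}\label{bundle}
Let $C$ and $C'$ be the curves over $F$ classified by $p$ and $q$. Let $F'$ be a finite extension of the function field $F(C)$ over which the $3$-torsion points of both Jacobians are rational. Then both curves have stable reduction at every divisorial valuation of $F'$. Let $\overline Y\to\Mb_{g,1}$ be the normalization of $\Mb_{g,1}$ in $F'$. We work on a smooth open subset $Y\subseteq\overline Y$ whose complement has codimension at least two, and we remove further subsets of codimension two when needed.

Over $Y$ we have stable models $\mathcal{C}$ and $\mathcal{C}'$ of the two curves, and a tautological section $z$ of $\mathcal{C}$. We write $\Lambda,\kappa,\psi$ for the objects on $Y$ attached to $(\mathcal{C},z)$, and $\Omega',\Lambda',\lambda',\delta',\kappa'$ for those attached to $\mathcal{C}'$. Set $N=z^*\omega_{\mathcal{C}/Y}^2$, a line bundle of class $2\psi$. At the generic point both $\Lambda$ and $\Lambda'$ are identified with $\Omega_{F/\CC}\otimes F'$. Evaluation at $z$ then gives a nonzero rational map of vector bundles
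$$v:\Lambda'\dashrightarrow\Lambda\longrightarrow N .$$

\smallskip\noindent(1) \textit{The poles of $v$.} The morphism $\overline Y\to\Mb_g$ has fibers of dimension one and factors through $\overline X$. So a prime divisor $Q\subset Y$ dominates either $\overline X$ or a prime divisor $P\subset\overline X$. In the first case $\Lambda'=\Lambda$ at the generic point of $Q$. In the second case Lemma \ref{lattice} gives $\Lambda'\subseteq\Lambda$ at this point, if $P$ is a boundary divisor of $X$ or is interior for both $X$ and $X'$.

By Theorem \ref{width} the remaining divisors $P$ are interior for $X$, and are boundary divisors of $X'$ of width at least $100$. Let $S$ be the pull-back to $Y$ of their sum. Then
\begin{equation}\label{S}
100\,S\leq\delta'
\end{equation}
as divisors. Let $Q$ be a component of $S$, of multiplicity $\mu$, and let $w$ be a local equation of $Q$. By Lemma \ref{lattice}, at the generic point of $Q$ the bundles $\Lambda$ and $\Lambda'$ are the pull-backs of $\Omega_X$ and $\Omega_X(\log P)$, and
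\begin{equation}\label{sub}
\Omega'+w^\mu\Lambda'\subseteq\Lambda .
\end{equation}

\smallskip\noindent(2) \textit{A vertical correction.} Let $\mathcal{X}\to\mathcal{C}'$ be the minimal resolution of the singularities lying over the points of codimension one of $Y$. After shrinking $Y$, the variety $\mathcal{X}$ is smooth and $f:\mathcal{X}\to Y$ is a family of semistable curves. Its dualizing sheaf $\omega$ is the pull-back of that of $\mathcal{C}'$.

Let $Q$, $\mu$, $w$ be as above. The fiber of $\mathcal{C}'$ over the generic point of $Q$ has exactly one node, with local equation $xy=w^n$, where $n\geq 100\mu$. In $\mathcal{X}$ it is replaced by a chain of $(-2)$-curves $E_1,\dots,E_{n-1}$. The functions $x,y,w$ vanish along $E_j$ to orders $j$, $n-j$, $1$. We set
$$E=\sum_Q\sum_{j=1}^{n-1}\min(j,n-j,\mu)\,E_j .$$
The coefficients are unchanged when the chain is reversed, so $E$ is a well defined divisor on $\mathcal{X}$. The self-intersection of the inner sum is $-2\mu$, and therefore
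\begin{equation}\label{E}
f_*(E^2)=-2S,\qquad f_*(E\cdot\omega)=0 .
\end{equation}
Consider a section of $f_*(\omega^2(-E))$ near the generic point of $Q$. At the node write it as $(c+xh_1+yh_2)(dx/x)^2$, where $c$ is a function on the base. It vanishes to order at least $\mu$ along $E_\mu$, and so do $x$ and $y$. Hence $w^\mu$ divides $c$. By (\ref{residue}) and (\ref{sub}) the section belongs to $\Lambda$. Thus $v$ restricts to a morphism
$$v:f_*(\omega^2(-E))\longrightarrow N .$$

\smallskip\noindent(3) \textit{The extension.} Consider the fiber of $f$ over a general point of a component of $S$. The line bundle $\omega^{-1}(E)$ has nonpositive degree on each $E_j$, because the coefficients of $E$ are concave in $j$. Any other component has genus $h\geq 1$, and the degree on it is $2-2h$. So $\omega^{-1}(E)$ has no sections on this fiber, and after shrinking $Y$ the same holds on every fiber. Hence $f_*(\omega^{-1}(E))=0$, and $R^1f_*(\omega^{-1}(E))$ is the vector bundle dual to $f_*(\omega^2(-E))$.

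Set $M=\omega(-E)\otimes f^*N^{-1}$. By the Leray spectral sequence
$$v\in H^0(Y,R^1f_*M^{-1})=H^1(\mathcal{X},M^{-1}).$$
This class defines an extension of vector bundles on $\mathcal{X}$
$$0\longrightarrow\OO_{\mathcal{X}}\longrightarrow V\longrightarrow M\longrightarrow 0 .$$
\end{Construction}

\begin{Proposition}\label{secant}
There is an integer $k<(g-1)/2$ such that $C_x\subseteq\Sec_k(C'_x)$ for a general $x\in X$.
\end{Proposition}
\begin{proof}
We keep the notation of Construction \ref{bundle}, and write divisor classes additively. For $\alpha,\beta\in\Pic(Y)_\QQ$ we write $\alpha\succeq\beta$ if the push-forward of $\alpha-\beta$ by the finite morphism $\overline Y\to\Mb_{g,1}$ is pseudo-effective. Note that $N\succeq 0$ and $S\succeq 0$.

First we show that the inequality
\begin{equation}\label{false}
(8g-8)N+8S\succeq\kappa'
\end{equation}
cannot hold. Using in turn (\ref{S}), (\ref{slope}) and Lemma \ref{compare}, it would give
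$$16(g-1)\psi\ \succeq\ 12\lambda'-\tfrac{27}{25}\delta'\ \succeq\ \tfrac12(13\lambda'-\delta')\ \succeq\ \tfrac1{14}\kappa .$$
For the middle step, the difference is $\frac{11}{2}\lambda'-\frac{29}{50}\delta'$, and $\frac{29}{50}s<\frac{11}{2}$. So $16(g-1)\psi-\frac1{14}\kappa$ would be pseudo-effective on $\Mb_{g,1}$. By Lemma \ref{origami} this forces $g\leq 112$, a contradiction.

Assume that $V$ is semistable on the geometric generic fiber of $f$. By Lemma \ref{bog} and (\ref{E})
$$-f_*(M^2)=(4g-4)N+2S-\kappa'\succeq 0 ,$$
which implies (\ref{false}). So $V$ is unstable on the geometric generic fiber.

The maximal destabilizing line subbundle is unique, hence defined over $F'$. It extends to a saturated invertible subsheaf $A\subset V$, of relative degree greater than $g-1$. The map $A\to M$ is nonzero, so $A=M(-D)$ for an effective divisor $D$ of relative degree $k<g-1$. Set $\theta=k/(2g-2)<1/2$. The section of $V\otimes A^{-1}$ given by the inclusion has no zeros in codimension one. So $c_2(V\otimes A^{-1})=(D-M)\cdot D$ is effective, and
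$$f_*(D^2)-f_*(\omega\cdot D)+f_*(E\cdot D)+kN\succeq 0 .$$
The $\QQ$-divisor $D-\theta\omega+\frac12E$ has relative degree zero. Lemma \ref{bog} and (\ref{E}) give
$$-f_*(D^2)+2\theta f_*(\omega\cdot D)-f_*(E\cdot D)-\theta^2\kappa'+\tfrac12S\succeq 0 .$$
Adding the two inequalities we get
$$kN+\tfrac12S-\theta^2\kappa'\succeq(1-2\theta)f_*(\omega\cdot D)\succeq 0 .$$
The last step holds because $\omega+\epsilon f^*\kappa'$ is semiample on $\mathcal{X}$ for every rational $\epsilon>0$. If $\theta\geq 1/4$ then dividing by $\theta^2$ we obtain (\ref{false}) again. Therefore $\theta<1/4$, that is $k<(g-1)/2$.

On the generic fiber the inclusion $M(-D)\subset M$ lifts to $V$. This means that $v$ maps to zero in $H^1(\omega^{-1}(D))$, or by Serre duality that $v\in\langle D\rangle$. Since $v$ is the generic point of the family of the bicanonical curves $C_x$, the statement follows.
\end{proof}

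To pass from secant varieties to curves we use the theorem of Bardelli and Pirola.

\begin{Theorem}[{\cite{BP}}]\label{BPthm}
Let $C$ be a very general curve of genus $g\geq 4$. Every irreducible curve of geometric genus $g$ on the Jacobian of $C$ is birational to $C$.
\end{Theorem}

\begin{Theorem}\label{main}
We have $p=q$. Furthermore, $\varphi$ extends to an isomorphism $\Mb_\Gamma\to\Mb_{\Gamma'}$, and is induced by a mapping class $\gamma$ such that $\gamma\Gamma\gamma^{-1}=\Gamma'$.
\end{Theorem}
\begin{proof}
Let $x\in X$ be very general, so that $C'_x$ is a very general curve. Let $k$ be minimal such that $C_x\subseteq\Sec_k(C'_x)$. By Proposition \ref{secant} we have $2k<g-1$. A divisor of degree at most $2g-3$ imposes independent conditions on quadratic differentials. So, if $D_1$ and $D_2$ have degree $k$, then $\langle D_1\rangle\cap\langle D_2\rangle$ is the span of their greatest common subdivisor. By the minimality of $k$, a general point of $C_x$ lies in the span of a unique divisor of degree $k$. This defines a morphism
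$$C_x\longrightarrow\Sym^kC'_x ,$$
which is not constant because $C_x$ spans the whole projective space.

A general curve of genus $g$ has no pencil of degree $k$, so $\Sym^kC'_x$ injects in the Jacobian of $C'_x$. This Jacobian is simple. Hence the image of $C_x$ generates it, and has geometric genus exactly $g$. It follows that $C_x$ is birational to its image, and Theorem \ref{BPthm} gives $C_x\cong C'_x$. So $p$ and $q$ agree at a very general point, and $p=q$.

Thus $\varphi$ corresponds to an isomorphism of extensions of $\CC(M_g)$. It extends to an isomorphism of the normalizations of $\Mb_g$ in these fields, and restricts to an isomorphism of \'etale covers of $M_g^\circ$. The preimage of $M_g^\circ$ in $T_g$ is the complement of an analytic subset of codimension at least two. So it is simply connected, and it is the universal cover of $M_g^\circ$, with group $\Mod_g$. An isomorphism between its quotients by $\Gamma$ and $\Gamma'$, as covers of $M_g^\circ$, is induced by an element $\gamma\in\Mod_g$ with $\gamma\Gamma\gamma^{-1}=\Gamma'$.
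\end{proof}

Conversely, every such $\gamma$ induces isomorphisms $M_\Gamma\to M_{\Gamma'}$ and $\Mb_\Gamma\to\Mb_{\Gamma'}$, and an element of $N(\Gamma)$ acts trivially on $M_\Gamma$ only if it lies in $\Gamma$. This completes the proof of Theorem \ref{thA}.

\begin{Example}
The moduli space of curves with a full symplectic level $r$ structure corresponds to the kernel of the surjection $\Mod_g\to Sp(2g,\ZZ/r\ZZ)$. So its group of birational automorphisms is $Sp(2g,\ZZ/r\ZZ)$.

The Prym moduli space $R_g$ corresponds to the stabilizer of a nonzero vector $y\in(\ZZ/2\ZZ)^{2g}$. The spin moduli spaces $S_g^+$ and $S_g^-$ correspond to the stabilizer of a quadratic form $\mathfrak{q}$ refining the intersection pairing. The transvection along a nonzero vector $w$ fixes $y$ if and only if $w\cdot y=0$, and it fixes $\mathfrak{q}$ if and only if $\mathfrak{q}(w)=1$. Hence $y$ and $\mathfrak{q}$ are determined by their stabilizers, which are therefore their own normalizers. We conclude that $\Bir(R_g)$, $\Bir(S_g^+)$ and $\Bir(S_g^-)$ are trivial. The three spaces have different degrees over $M_g$, so no two of them are birational.
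\end{Example}

\subsubsection*{Automorphisms of $\mathcal{K}_g$}
We regard the fields $\CC(M_\Gamma)$ as subfields of the field of meromorphic functions on $T_g$. Their union $\mathcal{K}_g$ is a Galois extension of $\CC(M_g)$. Its group is the profinite completion $\widehat{\Mod}_g$, and its finite subextensions are exactly the fields $\CC(M_\Gamma)$. The following statement is Theorem \ref{thB}.

\begin{Theorem}
Every $\CC$-automorphism of $\mathcal{K}_g$ is the identity on $\CC(M_g)$. Hence $\Aut(\mathcal{K}_g/\CC)\cong\widehat{\Mod}_g$.
\end{Theorem}
\begin{proof}
Let $\alpha$ be an automorphism. The field $\alpha^{-1}(\CC(M_g))$ is finitely generated over $\CC$, so it is contained in some $\CC(M_\Gamma)$. Then $\alpha(\CC(M_\Gamma))$ is a finitely generated subfield of $\mathcal{K}_g$ which contains $\CC(M_g)$. It is therefore equal to $\CC(M_{\Gamma'})$ for some $\Gamma'$. By Theorem \ref{main} the isomorphism $\alpha:\CC(M_\Gamma)\to\CC(M_{\Gamma'})$ is the identity on $\CC(M_g)$.
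\end{proof}

\end{document}
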